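# Simplicial complexity and systolic area: a short proof with the sharp logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babenko, Balacheff and Bulteau proved that the simplicial complexity κ of a group with no free factor ℤ is almost linear in its systolic area σ. They used this to count groups of bounded systolic area. We give a short proof from first principles, whose core is a counting argument on the vertices of a triangulation. It uses no regularization of metrics and applies to all non-free groups. It also gives κ = O(σ log²σ), which is the optimal order.

## 1. Introduction

Groups are finitely presentable. A *complex* is a finite connected simplicial complex of dimension at most 2. A *metric* on it is a piecewise smooth Riemannian metric. The *systole* is the least length of a non-contractible loop. The *systolic area* and the *simplicial complexity* of a group $G$ are

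$$
\sigma(G)=\inf_{\pi_1X\cong G,\ g}\frac{\operatorname{area}(X,g)}{\operatorname{sys}(X,g)^2},
\qquad
\kappa(G)=\min_{\pi_1X\cong G}\#\{\text{triangles of }X\}.
$$

Both vanish for free groups, with the convention $\sigma(1)=0$. If $G$ is not free, then $\kappa(G)\ge1$. A group has *free index zero* if it has no free factor $\mathbb Z$.

### Known results

The central theorem of Babenko, Balacheff and Bulteau [BBB, Theorem 1.2] says that a nontrivial group of free index zero satisfies

$$
2\pi\,\sigma(G)\le\kappa(G)\le 625\,s^{\,1+\frac{2(1+\ln5)}{\sqrt{\ln s}}},
\qquad s=2500\,\sigma(G). \tag{1}
$$

Let $\mathcal G(T)$ be the set of isomorphism classes of groups of free index zero with $\sigma\le T$. Let $\mathcal A(T)$ be the subset of finite abelian groups. In response to a question of Gromov [G96], Rudyak and Sabourau [RS] proved $|\mathcal G(T)|\le e^{O(T^3)}$. Using (1), [BBB, Theorem 1.1] gives constants $B,B',B''$ such that, for $T\ge2$,

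$$
\Big\lfloor 2^{\frac{\pi T}{1+2\sqrt3}}\Big\rfloor\le|\mathcal A(T)|\le|\mathcal G(T)|\le B^{\,T^{1+B'/\sqrt{\ln(B''T)}}}. \tag{2}
$$

To my knowledge these are the best upper bounds known, and the original proof of (1) is the only one. Later, Babenko and Moulla [BM] bounded the least number of *vertices* by $576\,\sigma(G)$ for groups of free index zero.

The proof of (1) rests on the regularization results [RS, Theorem 3.5 and Lemma 4.2]. These supply an almost extremal complex whose balls have at least quadratic area. The proof then estimates the areas of Gromov's admissible balls [G83], extracts a cover, identifies the fundamental group of its nerve, and counts triple intersections.

### What is new

**Theorem.** *Let $G$ be a non-free group. Then $2\pi\,\sigma(G)\le\kappa(G)$, and for every integer $k\ge1$,*

$$
\kappa(G)^{1-1/k}\le 900\,k^2\,\sigma(G). \tag{3}
$$

*Consequently $s=2500\,\sigma(G)$ exceeds $1$, and*

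$$
\kappa(G)\le 16\,s^{\,1+2/\sqrt{\ln s}}
\qquad\text{and}\qquad
\kappa(G)\le 11\,s\,(2+\ln s)^2. \tag{4}
$$

The first bound in (4) implies (1). The second has the optimal order of growth, as shown at the end of the paper.

**Corollary.** *The inequalities (2) hold. Moreover, there is a constant $C$ such that $|\mathcal G(T)|\le \exp(CT\ln^3T)$ for all $T\ge2$.*

The proof works with an arbitrary metric and quotes no result of systolic geometry. We triangulate finely and choose a cheapest set of vertices $Y$ that cuts the complex into small pieces. We then choose a cheapest set $Z$ that cuts $Y$ into small pieces. Collapsing the pieces preserves the fundamental group and destroys every triangle that misses $Z$. Minimality and a pigeonhole argument bound the number of triangles that meet $Z$.

### Sources of the ideas

Iterated minimal separators are due to Papasoglu [P], following Guth [Gu]; see also Nabutovsky [N]. Their version for vertex sets is due to Avvakumov, Balitskiy, Hubard and Karasev [ABHK]. Alpert [Al] used the last separator to bound the simplicial volume of manifolds, and proved an analogue of inequality (5) below for balls. The pigeonhole argument is the ball-growing technique of Awerbuch [Aw], a relative of Gromov's admissible balls. The hemispheres and spherical cones used in the constructions come from [BBB].

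The additional observation here is that (5) holds for neighbourhoods of arbitrary small sets. Ball growing makes such neighbourhoods disjoint, so the inequalities can simply be added.

## 2. The combinatorial inequality

**Proposition.** *Let $k,r\ge1$ be integers. Let $K$ be a complex with $M$ triangles and non-free fundamental group $G$. Suppose that every closed edge path with at most $8kr$ edges is contractible. Then*

$$
\kappa(G)^{1-1/k}\le 6M/r^2 .
$$

*Proof.* Let $V$ be the vertex set of $K$. Distances $d$ and closed balls $B(x,t)\subset V$ always refer to the edge-path metric of the whole of $K$. Call a set of vertices *small* if it lies in a ball of radius $2kr-1$. The *components* of a set of vertices are those of the subgraph it induces.

Let the weight $w(v)$ of a vertex be the number of triangles containing it. The weight of a set is the sum of the weights of its vertices, so $w(V)=3M$.

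A *separator* of $W\subset V$ is a subset $W'\subset W$ such that every component of $W\setminus W'$ is small. For example, $W$ is a separator of itself. Choose

- a separator $Y$ of $V$ of least weight, and then
- a separator $Z$ of $Y$ of least weight.

Put $N=w(Z)$. We show that $\kappa(G)\le N$ and that $N^{1-1/k}\le 6M/r^2$.

**Step 1: $\kappa(G)\le N$.** Partition $V$ into *pieces*: the components of $V\setminus Y$, the components of $Y\setminus Z$, and the single vertices of $Z$. Every piece is connected and small. Let $q$ send each vertex to its piece. Let $Q$ be the complex whose vertices are the pieces and whose simplices are the images under $q$ of the simplices of $K$.

A triangle of $K$ with no vertex in $Z$ has two vertices in $V\setminus Y$ or two in $Y\setminus Z$. These two are adjacent, so they lie in the same piece. Hence $Q$ has at most $N$ triangles.

It remains to see that $q_*:\pi_1K\to\pi_1Q$ is an isomorphism. It is onto because every edge of $Q$ lifts to $K$ and the pieces are connected.

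For injectivity, choose for each piece the centre of a ball of radius $2kr-1$ containing it. For each vertex $v$, let $\gamma_v$ be a shortest edge path from the centre chosen for its piece to $v$. To an oriented edge $uv$ of $K$ associate the path

$$
\gamma_u\cdot uv\cdot\gamma_v^{-1},
$$

which has fewer than $4kr$ edges. By hypothesis, any two paths this short with the same endpoints are homotopic relative to those endpoints. So the class of this path depends only on the pair $(q(u),q(v))$, and it is trivial if $q(u)=q(v)$.

We have thus assigned a path class in $K$ to each oriented edge of $Q$. Reversing the edge inverts the class. The product around a triangle of $Q$ is trivial, since it can be computed on a triangle of $K$. This defines a homomorphism $\psi:\pi_1Q\to\pi_1K$. For an edge loop $\alpha$ at the base vertex $v$ we have $\psi q_*[\alpha]=[\gamma_v\alpha\gamma_v^{-1}]$. Hence $q_*$ is injective, and $1\le\kappa(G)\le N$.

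**Step 2: neighbourhoods of subsets of $Z$ are heavy.** For a nonempty set $U\subset Z$, write

$$
U_t=\{v\in V: d(v,U)\le t\},\qquad S_t=\{v\in V: d(v,U)=t\}.
$$

We claim that

$$
w(U_r)\ge \tfrac12r^2\,w(U)\qquad\text{whenever $U_r$ is small.} \tag{5}
$$

Let $(W,W')$ be either $(V,Y)$ or $(Y,Z)$, and let $1\le t\le r$. Then $(W'\setminus U_t)\cup(W\cap S_t)$ is another separator of $W$. Indeed, a component of its complement in $W$ misses $S_t$, so it lies either inside $U_{t-1}$ or outside $U_t$. In the first case it is small because $U_r$ is. In the second case it is a connected subset of $W\setminus W'$, so it is again small.

Minimality of $W'$ therefore gives

$$
w(W\cap S_t)\ge w(W'\cap U_t).
$$

Applying this first to $(V,Y)$ and then to $(Y,Z)$, we get

$$
w(S_t)\ \ge\ w(Y\cap U_t)\ \ge\ \sum_{i=1}^t w(Y\cap S_i)\ \ge\ t\,w(U).
$$

Summing over $t=1,\dots,r$ proves (5).

**Step 3: adding up.** Start with $Z'=Z$, and repeat the following as long as $w(Z')>0$. Pick $z\in Z'$ with $w(z)\ge1$, and put

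$$
m_j=w\big(Z'\cap B(z,2jr)\big),\qquad j=0,\dots,k.
$$

Since $m_0\ge1$ and $m_k\le N$, some $j\le k-1$ satisfies $m_{j+1}\le N^{1/k}m_j$. Record the set $U=Z'\cap B(z,2jr)$. Then delete from $Z'$ all vertices of the larger ball $B(z,2(j+1)r)$.

The recorded sets have three properties.

- The weight deleted when $U$ is recorded is at most $N^{1/k}w(U)$.
- The set $U_r$ lies in $B(z,(2k-1)r)$, so it is small.
- Every set recorded after $U$ is at distance more than $2r$ from $U$. So the sets $U_r$ are pairwise disjoint.

The total weight deleted is $N$. Summing over the recorded sets and using (5),

$$
N\ \le\ N^{1/k}\sum_U w(U)\ \le\ N^{1/k}\,\frac2{r^2}\sum_U w(U_r)\ \le\ N^{1/k}\,\frac{6M}{r^2}.
$$

Together with Step 1, this proves the Proposition. ∎

## 3. Proof of the Theorem

### The upper bounds

We pass from area to triangles by laying a grid on each face.

**Lemma.** *Let $(X,g)$ be a complex of area less than $A$. For all sufficiently small $h>0$, it has a subdivision with at most $7A/(3h^2)$ triangles in which every edge has length at most $h$.*

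*Proof.* First subdivide $X$ so that $g$ is smooth and nearly constant, in affine coordinates, on each triangle $\Delta$. We can then choose a constant Euclidean metric $g_\Delta\ge g$ on each $\Delta$ so that the Euclidean areas still sum to less than $A$. These metrics need not agree along edges. They are fixed from now on, independently of $h$.

Cut each Euclidean triangle $\Delta$ along a grid of equilateral triangles of side $h$. The resulting cells are convex polygons with at most six sides and diameter at most $h$. The cells that miss $\partial\Delta$ are whole grid triangles, of area $\sqrt3h^2/4$. So $X$ contains at most $4A/(\sqrt3h^2)$ of them. There are only $O(1/h)$ other cells, since their grid triangles lie within distance $h$ of some $\partial\Delta$.

Subdivide each edge of $X$ at all cell corners lying on it, from all adjacent faces. This uses $O(1/h)$ points. Triangulate each cell that meets $\partial\Delta$ by coning its subdivided boundary from an interior point. Finally, cut the edges of $X$ that lie in no triangle into segments of length at most $h$.

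The result is a simplicial subdivision whose edges have $g$-length at most $h$. It has at most $4A/(\sqrt3h^2)+O(1/h)$ triangles, and $4/\sqrt3<7/3$. ∎

*Proof of (3).* Fix $k$ and let $A>\sigma(G)$. By scaling, there is a complex with fundamental group $G$, systole greater than $1$ and area less than $A$. Apply the Lemma with $h=1/(8kr)$, where $r$ is a large integer. A closed edge path with at most $8kr$ edges has length at most $1$, so it is contractible. The Proposition gives

$$
\kappa(G)^{1-1/k}\le\frac6{r^2}\cdot\frac{7A}{3}\,(8kr)^2=896\,k^2A .
$$

Now let $A\to\sigma(G)$. ∎

*Proof of (4).* Taking $k=1$ in (3) gives $\sigma(G)\ge1/900$, so $s>1$. Given a real $u>0$, take $k=1+\lceil u\rceil$. Since $k\le 2^{k-1}$ and $k\le u+2$, inequality (3) gives

$$
\kappa(G)\le (k^2s)^{1+\frac1{k-1}}\le 4\,(u+2)^2\,s^{1+1/u}.
$$

For $u=\sqrt{\ln s}$ we have $(u+2)^2\le4e^u=4s^{1/u}$, which gives the first bound. For $u=\ln s$ we have $4s^{1/u}=4e<11$, which gives the second. ∎

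### The lower bound

This is the easy half, and we argue as in [BBB].

**Observation.** *Attach Riemannian discs along closed edge paths of a metric graph $\Gamma$, preserving arc length. Suppose that every embedded cycle of $\Gamma$ has length at least $L$. Suppose also that, in each disc, any path shorter than $L$ between boundary points can be replaced by a boundary path that has the same endpoints and is no longer. Then the systole is at least $L$.*

Indeed, take a loop shorter than $L$, which we may assume piecewise linear. If it lies in one open disc, it is contractible. Otherwise the replacements homotope it into $\Gamma$ without lengthening it. Its image then contains no embedded cycle, so it is again contractible.

Now take a complex for $G$ with $\kappa(G)$ triangles. Give each edge length $1/3$. Make each triangle a round hemisphere with equator of length $1$, and hence with area $1/(2\pi)$. The shorter equatorial arc between two points is a shortest path in the hemisphere, so the Observation applies with $L=1$. Thus $\sigma(G)\le\kappa(G)/(2\pi)$. This completes the proof of the Theorem. ∎

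## 4. Proof of the Corollary

**Upper bound.** Let $G$ have free index zero, and let $K$ be a complex for $G$ with at most $n$ triangles. Let $K'$ be the union of these triangles. We obtain $K$ from $K'$ by adding vertices and edges. So $G$ is the free product of the fundamental groups of the components of $K'$ and a free group. That free group is trivial by hypothesis, so $K'$ determines $G$.

We can describe $K'$ by a list of $n$ triples from $\{1,\dots,3n\}$, with repetitions allowed. (Represent the trivial group by a single triangle.) Hence there are at most $(3n)^{3n}$ such groups.

By (4), a single $n=O(T\ln^2T)$ works for all groups in $\mathcal G(T)$. Therefore $|\mathcal G(T)|\le\exp(CT\ln^3T)$ for $T\ge2$. Since

$$
\ln^3T\le 720\,e^{\sqrt{\ln T}}=720\,T^{1/\sqrt{\ln T}},
$$

the upper bound in (2) follows with $B=e^{720C}$ and $B'=B''=1$.

**Lower bound.** Let $m\ge2$ have binary digits $1,b_1,\dots,b_n$, read from the left. Then $\mathbb Z/m$ has the presentation with generators $a_0,\dots,a_{n-1}$ and relations

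$$
a_i=a_{i-1}^2\,a_0^{\,b_i}\qquad(1\le i\le n),
$$

where $a_n$ stands for the identity. The relators have total length at most $4n-1$.

Build the presentation complex on a wedge of circles of length $\pi$. Give a disc whose boundary has length $\ell$ the spherical cone metric

$$
d\rho^2+\sin^2\!\rho\;d\theta^2,\qquad 0\le\rho\le\pi/2,\quad\theta\in\mathbb R/\ell\mathbb Z .
$$

Its area is $\ell$. Cutting the discs into small spherical triangles gives a complex with a piecewise smooth metric.

The Observation applies with $L=\pi$. A path shorter than $\pi$ between boundary points misses the apex, so it develops onto the unit hemisphere with $\theta$ as longitude. Reaching the meridian opposite its starting point and then returning to the equator would take length at least $\pi$. So the net change of $\theta$ has absolute value less than $\pi$, and this value is the spherical distance between the developed endpoints. The boundary path with the same change of $\theta$ is therefore no longer.

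It follows that

$$
\sigma(\mathbb Z/m)\le(4n-1)/\pi\qquad\text{for } 2\le m<2^{n+1}.
$$

Given $T\ge2$, put $n=\lfloor(\pi T+1)/4\rfloor\ge1$. Then $|\mathcal A(T)|\ge2^{n+1}-2$. On the other hand, $\pi T<4n+3$ and $1/(1+2\sqrt3)<0.225$, so

$$
2^{\frac{\pi T}{1+2\sqrt3}}<2^{\,0.9(n-1)+1.575}<3\cdot2^{n-1}\le2^{n+1}-1 .
$$

Taking integer parts gives the lower bound in (2). ∎

**Remark (optimality).** Buser and Sarnak [BS] constructed closed hyperbolic surfaces of arbitrarily large genus $g$ with systole at least $\frac43\ln g-O(1)$. Their area is $4\pi(g-1)$, so their fundamental groups have $\sigma=O(g/\ln^2g)$.

These groups have free index zero. By the description through $K'$ above, each is generated by at most $3\kappa$ elements, so $\kappa\ge 2g/3$. Along this sequence, $\sigma\to\infty$ by (4), and $\kappa\ge c\,\sigma\ln^2\sigma$ for a constant $c>0$. Thus the second bound in (4) is optimal up to a constant factor. This remark is the only place where a result from the references is used.

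## References

[Al] H. Alpert, *Simplicial volume and 0-strata of separating filtrations*, J. Topol. Anal. 17 (2025), 1795–1820; arXiv:2211.06362.

[ABHK] S. Avvakumov, A. Balitskiy, A. Hubard and R. Karasev, *Systolic inequalities for the number of vertices*, arXiv:2106.10429.

[Aw] B. Awerbuch, *Complexity of network synchronization*, J. ACM 32 (1985), 804–823.

[BBB] I. Babenko, F. Balacheff and G. Bulteau, *Systolic geometry and simplicial complexity for groups*, arXiv:1501.01173.

[BM] I. Babenko and T. Moulla, *The Karoubi–Weibel complexity for groups*, Enseign. Math. 70 (2024), 197–230.

[BS] P. Buser and P. Sarnak, *On the period matrix of a Riemann surface of large genus*, Invent. Math. 117 (1994), 27–56.

[G83] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.

[G96] M. Gromov, *Systoles and intersystolic inequalities*, Actes de la Table Ronde de Géométrie Différentielle, Soc. Math. France (1996), 291–362.

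[Gu] L. Guth, *Systolic inequalities and minimal hypersurfaces*, arXiv:0903.5299.

[N] A. Nabutovsky, *Linear bounds for constants in Gromov's systolic inequality and related results*, Geom. Topol. 26 (2022), 3123–3142.

[P] P. Papasoglu, *Uryson width and volume*, Geom. Funct. Anal. 30 (2020), 574–587.

[RS] Y. Rudyak and S. Sabourau, *Systolic invariants of groups and 2-complexes via Grushko decomposition*, Ann. Inst. Fourier 58 (2008), 777–800.
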